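\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\id}{\mathsf{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Proj}{\mathrm{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\title{The CLT for the word length on linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
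Let $G$ be an infinite finitely generated linear group with no infinite solvable normal subgroup, such as $\SL_d(\Z)$ or another higher-rank lattice. We show that adding enough generic elements to any finite generating set of $G$ gives a Cayley graph in which the distance from the simple random walk to the identity satisfies a Central Limit Theorem. In these graphs the distance from the walk to geodesics has exponential tails, even when $G$ has no non-elementary action on a hyperbolic space. The results extend to wreath products with base $G$ and to groups acting properly on products of hyperbolic spaces. We also exhibit a non-amenable linear group on which the Central Limit Theorem fails in every Cayley graph.
\end{abstract}
\maketitle

\section{Introduction}

By the classical Central Limit Theorem (CLT), a sum of $n$ independent, identically distributed, square integrable real random variables has Gaussian fluctuations of order $\sqrt n$ around its mean. When the summands are replaced by elements of a group, a natural substitute for the sum is the distance from their product to the identity.

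Let $G$ be a group with a finite symmetric generating set $S$, word length $|\cdot|_S$ and word metric $d_S$. Given a finitely supported probability measure $\mu$ on $G$, the \emph{$\mu$-random walk} is $Z_n=X_1\cdots X_n$, where the $X_i$ are independent with law $\mu$. Kingman's theorem \cite{Kin} shows that $|Z_n|_S/n$ converges almost surely to a constant $\ell$, the \emph{asymptotic drift}. We say that \emph{the CLT holds} if there is $\sigma>0$ for which
\[
\frac{|Z_n|_S-\ell n}{\sigma\sqrt n}
\]
converges in law to a standard Gaussian.

The known proofs of the CLT for non-amenable groups rely on negative curvature. Mathieu and Sisto \cite{MS} proved it for acylindrically hyperbolic groups, and Chaudkhari, Gorski and Silva \cite{CGS} proved it for wreath products whose base is acylindrically hyperbolic. The latter authors point out that the previously known non-trivial examples were all either virtually abelian or negatively curved in a strong sense. Groups of matrices are a conspicuous gap in this list. The CLT for $\log\|Z_n\|$ goes back to Furstenberg and Kesten \cite{FK}, but to our knowledge the CLT for the word length was not known in any Cayley graph of $\SL_3(\Z)$.

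The purpose of this paper is to prove the CLT for linear groups, with no curvature assumption. We call a probability measure $\mu$ \emph{balanced on $S$} if its support is $S$ and $\mu(s)\le |S|^{-35/36}$ for all $s\in S$. The uniform measure, which gives the simple random walk, is balanced. A balanced measure need not be symmetric. For a finite symmetric generating set $S_0$ we consider the \emph{random enlargement}
\[
S_{k,N}\coloneqq S_0\cup\{g_1^{\pm1},\dots,g_k^{\pm1}\},
\]
where $g_1,\dots,g_k$ are the positions at time $N$ of $k$ independent simple random walks with steps in $S_0$.

\begin{thm}\label{thm:main}
Let $G$ be an infinite finitely generated linear group, over any field, that has no infinite solvable normal subgroup. Then every finite symmetric generating set $S_0$ of $G$ is contained in a finite symmetric generating set $S$ such that the following hold for every measure $\mu$ balanced on $S$.
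\begin{enumerate}
\item The drift $\ell$ is positive, and there is $\sigma>0$ such that $(|Z_n|_S-\ell n)/(\sigma\sqrt n)$ converges in law to a standard Gaussian.
\item For each $p>1$ there is $C_p$ with $\E\big||Z_n|_S-\ell n\big|^p\le C_p\,n^{p/2}$ for all $n\ge1$.
\item There is $C$ such that, for all $0\le m\le n$ and $t\ge0$,
\begin{equation}\label{eq:track}
\Prob\big(d_S(Z_m,\gamma)\ge t\text{ for some geodesic $\gamma$ from $\id$ to $Z_n$}\big)\le C\,2^{-t}.
\end{equation}
\end{enumerate}
Moreover, such generating sets are generic: for every sufficiently large $k$, the probability that $S=S_{k,N}$ has these properties tends to $1$ as $N\to\infty$.
\end{thm}

The hypothesis holds for every finitely generated Zariski dense subgroup of a non-trivial semisimple algebraic group. Examples are $\SL_d(\Z)$, $\mathrm{Sp}_{2d}(\Z)$, $\SL_3(\Z[x])$, $\SL_3(\mathbb F_p[x])$, thin groups, and all lattices in connected semisimple linear Lie groups without compact factors. Discreteness is not required.

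In Theorem \ref{thm:main} one cannot allow \emph{every} generating set. Let $B$ be the ball of radius one in the free group $F_2$, and generate $F_2\times F_2$ by $B\times B$. The length of $(u,v)$ is $\max(|u|,|v|)$, and the two coordinates of the simple random walk are independent. The limit law is therefore the maximum of two independent Gaussians. Our second result shows that the hypothesis on $G$ cannot be weakened to non-amenability either.

\begin{thm}\label{thm:counter}
Let $G=\big(\bigoplus_{\Z^2}\Z/2\Z\big)\rtimes F_2$, where $F_2$ acts by translations through its abelianization. This is a finitely generated non-amenable linear group. For every finite symmetric generating set $S$, and every symmetric finitely supported probability measure $\mu$ whose support generates $G$, there is $c>0$ such that
\[
\Prob\Big(|Z_n|_S-\ell n\ge \frac{c\,n}{(\log n)^2}\Big)\ge c\qquad\text{for all large }n.
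\]
In particular, the CLT fails in every Cayley graph of $G$.
\end{thm}

The proof of Theorem \ref{thm:main} goes through a criterion that does not mention matrices (Theorem \ref{thm:criterion}), and it applies to other groups as well.

\begin{thm}\label{thm:more}
In each of the following cases, for every sufficiently large $k$, the probability that $S$ has properties \textup{(1)--(3)} of Theorem \ref{thm:main} for all balanced measures tends to $1$ as $N\to\infty$.
\begin{enumerate}
\item[(a)] $G=A\wr H$, where $A$ is any finitely generated group and $H$ is as in Theorem \ref{thm:main}. Here $S$ is the standard generating set made of a fixed finite symmetric generating set of $A$ and a random enlargement $S_{k,N}\subset H$.
\item[(b)] $G$ is finitely generated and acts by isometries on finitely many separable geodesic hyperbolic spaces, each action has two independent loxodromic elements, and the diagonal action on the product is metrically proper. Here $S=S_{k,N}$.
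\end{enumerate}
\end{thm}

Part (a) gives the CLT for lamplighter groups such as $\Z/2\Z\wr\SL_3(\Z)$. Part (b) covers the finitely presented simple groups of Burger and Mozes \cite{BM}.

The estimate \eqref{eq:track} is familiar in hyperbolic groups. The following facts about $\SL_d(\Z)$, $d\ge3$, show that here it needs a different explanation.
\begin{enumerate}
\item This group has no non-elementary action on a hyperbolic space \cite{Hae}, so the geometric arguments of \cite{MS,CGS} do not apply.
\item It has linear divergence \cite{DMS}, so the criterion of \cite{CCHR} does not apply.
\item Its word metrics are quasi-isometric to the metric induced by the symmetric space \cite{LMR}. In that space the analogue of \eqref{eq:track} is false, because the Cartan projection of $Z_n$ fluctuates at scale $\sqrt n$ in all directions \cite{BQbook}.
\end{enumerate}

We replace geometry by counting. Suppose that a geodesic stays away from a stretch of the walk of length $n$. We then have two words of length at most about $n$ which have nearly the same product, but whose paths do not meet. We read the two words together, and keep track of the group element $z$ that carries one path to the other. A ping-pong property of the generators shows that, at most steps, there are only two possibilities. Either the next letter of one word lies in a short list determined by $z$, or the next letters of the two words are equal. If the first possibility is frequent, the stretch of the walk has a short description, and so it is unlikely. Otherwise $z$ is conjugated by a random letter at almost every step, and a spectral gap makes it unlikely that the two paths come back together.

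This argument needs a very large number of generators. It does not decide whether the CLT holds for a prescribed generating set, such as the elementary matrices in $\SL_3(\Z)$.

\subsection{Background}
For free groups the CLT was proved by Sawyer and Steger \cite{SS} and by Ledrappier \cite{Led}. Bj\"orklund \cite{Bjo} treated the Green metric on hyperbolic groups, and Benoist and Quint \cite{BQhyp} treated their word metrics. Mathieu and Sisto \cite{MS} introduced the method of deviation inequalities, which we use here. Chawla, Choi, He and Rafi \cite{CCHR} covered groups with a superlinear divergent geodesic. For wreath products, besides \cite{CGS}, Erschler and Zheng \cite{EZ} found a non-Gaussian limit law over $\Z$ and a law of large numbers over $\Z^2$. Bj\"orklund \cite{Bjo} observed that a simple random walk on $(\Z\wr\Z)\times F_2$ can violate the CLT. That observation concerns a particular word metric, whereas Theorem \ref{thm:counter} concerns all of them.

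For products of matrices, the CLT for the norm was developed after \cite{FK} by Le Page \cite{LeP}, Guivarc'h and Raugi \cite{GR}, and Benoist and Quint \cite{BQlin}. Even in a cocompact lattice, $\log\|g\|$ is only known to determine $|g|_S$ up to multiplicative and additive constants, which says nothing at scale $\sqrt n$.

Several of our tools have a history. Ping-pong on projective spaces is due to Tits \cite{Tits}, and we use representations constructed by Breuillard and Gelander \cite{BG}. Condition (S1) below is a version of the Schottky sets of \cite{AMS,BMSS,Gou}. Aoun \cite{Aou} showed that independent random walks on a linear group play ping-pong, using the asymptotic independence of the two ends of a long random word. A spectral gap for conjugation is the opposite of inner amenability in the sense of Effros \cite{Eff}. Choi \cite{Choi} enlarged generating sets by large Schottky sets in order to count pseudo-Anosov mapping classes. An earlier theorem that holds in a suitably chosen Cayley graph is that of Pak and Smirnova-Nagnibeda on percolation \cite{PSN}. The main new ingredient here is the counting argument of Section \ref{sec:count}.

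\subsection{Organization}
Section \ref{sec:prelim} fixes notation and states the facts about linear groups that we need. Section \ref{sec:MS} derives the CLT from \eqref{eq:track}. Section \ref{sec:count} contains the deterministic part of the argument, Lemma \ref{lem:count}. In Section \ref{sec:proof} we turn this lemma into a criterion for \eqref{eq:track} and prove Theorems \ref{thm:main} and \ref{thm:more}. Theorem \ref{thm:counter} is proved in Section \ref{sec:counter}.

\section{Preliminaries}\label{sec:prelim}

Generating sets are finite and symmetric, and they may contain the identity. We refer to their elements as \emph{letters}. Paths in a Cayley graph are identified with their sequences of vertices.

\subsection{Random enlargements}\label{sub:coupling}
Let $\nu$ be the uniform measure on $S_0$, and put $I=\{\pm1,\dots,\pm k\}$. We construct the sets $S_{k,N}$, $N\ge1$, on one probability space. Take independent sequences $\omega^i$, $i\in I$, with law $\nu^{\N}$, and for $i>0$ set
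\[
g_i=\big(\omega^i_1\cdots\omega^i_{\lceil N/2\rceil}\big)\big(\omega^{-i}_1\cdots\omega^{-i}_{\lfloor N/2\rfloor}\big)^{-1},\qquad g_{-i}=g_i^{-1}.
\]
Since $\nu$ is symmetric, each $g_i$, $i\in I$, is a product of $N$ independent letters with law $\nu$. Its first $\lfloor N/2\rfloor$ letters are those of $\omega^i$. Its last $\lfloor N/2\rfloor$ letters, read backwards, are those of the letterwise inverse $\check\omega^{-i}$ of $\omega^{-i}$. We write $D=\{g_i:i\in I\}$, so that $S_{k,N}=S_0\cup D$.

\begin{lem}\label{lem:coupling}
Let $\phi$ be a measurable map from $S_0^{\N}$ to a separable metric space. Suppose that $\omega$ and $\omega^{(N)}$ both have law $\nu^{\N}$ and share their first $\lfloor N/2\rfloor$ letters. Then $\phi(\omega^{(N)})\to\phi(\omega)$ in probability.
\end{lem}

\begin{proof}
Given $\varepsilon>0$, there is a map $\phi'$ that depends on finitely many letters and is $\varepsilon$-close to $\phi$ outside a set of measure $\varepsilon$. For large $N$ we have $\phi'(\omega^{(N)})=\phi'(\omega)$.
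\end{proof}

\subsection{Projective representations}
Let $\K$ be a local field and $d\ge2$. A homomorphism $\rho\colon G\to\PGL_d(\K)$ is \emph{strongly irreducible} if its image preserves no non-empty finite union of proper non-zero subspaces of $\K^d$. It is \emph{proximal} if some element of its image has a simple eigenvalue whose absolute value exceeds that of all other eigenvalues. The next statement is part of \cite[Theorem 4.3]{BG}. The algebraic group in it need not be connected.

\begin{thm}[Breuillard--Gelander]\label{thm:BG}
Let $\mathbf H$ be a linear algebraic group over a finitely generated field $K$, whose identity component is semisimple and non-trivial. Let $\Gamma\le\mathbf H(K)$ be finitely generated and Zariski dense. Then there are an embedding of $K$ in a local field $\K$, an integer $d\ge2$, and a homomorphism $\mathbf H\to\PGL_d$ defined over $\K$ whose restriction to $\Gamma$ is strongly irreducible and proximal.
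\end{thm}

\begin{cor}\label{cor:reps}
Let $G$ be as in Theorem \ref{thm:main}. There are $a\ge1$ and strongly irreducible proximal representations $\rho_t\colon G\to\PGL_{d_t}(\K_t)$, $1\le t\le a$, over local fields, such that $\bigcap_t\ker\rho_t$ is finite.
\end{cor}

\begin{proof}
A virtually solvable group has a characteristic solvable subgroup of finite index. Hence every virtually solvable normal subgroup of $G$ is finite, and $G$ itself is not virtually solvable.

Let $\mathbf G$ be the Zariski closure of $G$ over an algebraically closed field, and let $\mathbf R$ be its radical. Then $\mathbf G^0/\mathbf R$ is a non-trivial almost direct product of simple factors, which $\mathbf G$ permutes. For each orbit $O$ of factors, let $\mathbf N_O\le\mathbf G^0$ be the preimage of the product of the factors outside $O$. The group $\mathbf G/\mathbf N_O$ and the image of $G$ in it are defined over a finitely generated field, so Theorem \ref{thm:BG} gives a representation $\rho_O$ of $\mathbf G/\mathbf N_O$.

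The identity component of its kernel is the product of an invariant set of factors in $O$. This set is not all of $O$, because a proximal element has infinite order. It is therefore empty. Viewing the $\rho_O$ as representations of $\mathbf G$, we see that the identity component of their common kernel lies in $(\bigcap_O\mathbf N_O)^0=\mathbf R$. The common kernel in $G$ is thus virtually solvable and normal, so it is finite.
\end{proof}

We regard $\PGL_d(\K)$ as a subset of the compact projective space $\Proj(\mathrm{M}_d(\K))$ of non-zero matrices up to scalars. The following theorem goes back to Furstenberg and to Guivarc'h and Raugi \cite{GR}. For general local fields see \cite[Lemma 4.6 and Proposition 4.7]{BQbook}. Its second item is the first one applied to the transposed matrices.

\begin{thm}\label{thm:furstenberg}
Let $\rho\colon G\to\PGL_d(\K)$ be strongly irreducible and proximal. There are measurable maps $\mathsf v\colon S_0^{\N}\to\Proj(\K^d)$ and $\mathsf f\colon S_0^{\N}\to\Proj((\K^d)^*)$, whose laws under $\nu^{\N}$ give mass zero to every proper projective subspace, such that for almost every $\omega$:
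\begin{enumerate}
\item every accumulation point of $\rho(\omega_1\cdots\omega_n)$ has rank one and image $\mathsf v(\omega)$;
\item every accumulation point of $\rho(\omega_n\cdots\omega_1)$ has rank one and kernel $\ker\mathsf f(\omega)$.
\end{enumerate}
\end{thm}

\subsection{Wreath products}
The elements of $A\wr H=\bigoplus_HA\rtimes H$ are pairs $(f,h)$, where $h\in H$ and $f\colon H\to A$ is finitely supported. We identify $H$ with the set of pairs with trivial $f$, and $A$ with the copy of $A$ indexed by $\id_H$. The union of a generating set of $A$ and a generating set of $H$ is a \emph{standard} generating set. For $s\in H$ we have $s(f,h)s^{-1}=(s.f,shs^{-1})$, and $\supp(s.f)=s\cdot\supp f$.

\section{Deviation inequalities and their consequences}\label{sec:MS}

The \emph{defect} of the word length along the walk is
\[
\Psi_{m,n}\coloneqq |Z_m|_S+d_S(Z_m,Z_{m+n})-|Z_{m+n}|_S\ge0.
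\]
We use the following special case of \cite[Lemma 3.4, Theorem 4.2 and Theorem 4.9]{MS}.

\begin{thm}[Mathieu--Sisto]\label{thm:MS}
Let $\mu$ be finitely supported, and suppose that $\sup_{m,n}\E\,\Psi_{m,n}^p<\infty$ for all $p\ge1$. Then $\E|Z_n|_S-\ell n$ is bounded, and $(|Z_n|_S-\ell n)/\sqrt n$ converges in law to a centered Gaussian of variance $\sigma^2\ge0$. For every $p>1$ we have $\E\big||Z_n|_S-\E|Z_n|_S\big|^p=O(n^{p/2})$.
\end{thm}

\begin{prop}\label{prop:MS}
Let $G$ be infinite and let $\mu$ have support $S$. If \eqref{eq:track} holds, then so do properties \textup{(1)} and \textup{(2)} of Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
For a geodesic $\gamma$ from $\id$ to $Z_{m+n}$ we have $\Psi_{m,n}\le2d_S(Z_m,\gamma)$. So Theorem \ref{thm:MS} applies, and it remains to show that $\ell$ and $\sigma$ are positive. Since $G$ is infinite and $S$ generates it, $\E|Z_n|_S\to\infty$. As $\E|Z_n|_S-\ell n$ is bounded, $\ell>0$.

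The positivity of $\sigma$ is also treated in \cite[Theorem 4.12]{MS}, and here is a direct argument. Write $\mu*\mu=\theta\delta_{\id}+(1-\theta)\mu'$ with $0<\theta<1$ and $\mu'$ a probability measure. Then $Z_{2n}$ has the law of the $\mu'$-random walk at an independent time with law $\mathrm{Bin}(n,1-\theta)$. Put $n'=n+\lfloor\sqrt n\rfloor$. By the de Moivre--Laplace theorem, the total variation distance between $\mathrm{Bin}(n,1-\theta)$ and $\mathrm{Bin}(n',1-\theta)$ stays bounded away from $1$. The same is then true for the laws of $Z_{2n}$ and $Z_{2n'}$. If $\sigma$ were zero, $|Z_{2n}|_S$ and $|Z_{2n'}|_S$ would concentrate within $o(\sqrt n)$ of $2\ell n$ and $2\ell n+2\ell\sqrt n$ respectively. This is a contradiction.
\end{proof}

\section{Deterministic bounds on the number of bypassed words}\label{sec:count}

In this section $G$ is any group with a finite symmetric generating set $S$, and $q=|S|$. Our aim is to count the stretches of a trajectory that a geodesic can avoid. We will do so in the presence of the following structure.

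\begin{defin}\label{def:structure}
Let $b\ge1$. A \emph{Schottky structure with constant $b$} on $(G,S)$ consists of a finite set $E\subset G$ containing $\id$, a non-empty $G$-set $M$, and subsets $U_s\subset M$ and $V_s\subset G$ for $s\in S$, possibly empty, with the following properties.
\begin{enumerate}
\item[(S1)] Each $\xi\in M$ lies in at most $b$ of the sets $U_s$, and $s\xi\in U_s$ for all but at most $b$ letters $s$.
\item[(S2)] For each $z\in G\setminus E$ there is a set $B_z$ of at most $b$ letters such that $U_x\cap zU_y=\emptyset$ for all distinct $x,y\in S\setminus B_z$.
\item[(S3)] Each $z\in G$ lies in at most $b$ of the sets $V_s$. If $z\notin E$, then $szs^{-1}\in V_s$ for all but at most $b$ letters $s$.
\end{enumerate}
\end{defin}

Fix such a structure, and let $R=\max_{z\in E}|z|_S$.

\begin{defin}\label{def:bypassed}
A word $\mathbf x=(x_1,\dots,x_n)\in S^n$, $n\ge2$, is \emph{bypassed} if there are $u,v\in E$ and a word $\mathbf y=(y_1,\dots,y_m)\in S^m$, with $0\le m\le n+2R$, such that
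\[
u\,y_1\cdots y_m=x_1\cdots x_n\,v
\]
and such that the \emph{offsets} $z_{i,j}\coloneqq(x_1\cdots x_i)^{-1}u\,y_1\cdots y_j$ lie outside $E$ for all $0<i<n$ and $0\le j\le m$.
\end{defin}

\begin{lem}\label{lem:count}
The number of bypassed words of length $n$ is at most $C\big(100\,b^2q^{17/18}\big)^n$, where $C$ does not depend on $n$.
\end{lem}

The three conditions have separate roles. By (S1), most letters of a typical word can be recovered from the image of a single point under its product. By (S2), an offset cannot match many of the sets $U_y$ with different sets $U_x$. Condition (S3) handles the remaining case, in which $\mathbf x$ and $\mathbf y$ are almost the same word.

\begin{proof}[Proof of Lemma \ref{lem:count}]
Put $\alpha=1/18$. Throughout the proof, $C$ denotes constants that depend only on $b$, $q$, $|E|$ and $R$. Fix $o\in M$, and for each bypassed word $\mathbf x$ fix $u,v,\mathbf y$ as in Definition \ref{def:bypassed}. Define
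\[
\xi_i=x_{i+1}\cdots x_n\,v\,o\quad(0\le i\le n),\qquad \eta_j=y_{j+1}\cdots y_m\,o\quad(0\le j\le m).
\]
Then $z_{0,0}=u$, $z_{n,m}=v$, and
\begin{equation}\label{eq:offset}
\xi_i=z_{i,j}\,\eta_j\qquad\text{for all }i,j.
\end{equation}
Call the letter $x_i$ \emph{good} if $\xi_{i-1}\in U_{x_i}$, and call $y_j$ \emph{good} if $\eta_{j-1}\in U_{y_j}$. The other letters are \emph{bad}. Since $\xi_{i-1}=x_i\xi_i$, condition (S1) has two consequences. Given $\xi_i$, there are at most $b$ possibilities for a bad letter $x_i$. Given $\xi_{i-1}$, there are at most $b$ possibilities for a good letter $x_i$. The same holds for $\mathbf y$.

\begin{claim}\label{claim:bad}
There are at most $C(4b^2q^{1-\alpha})^n$ bypassed words for which $\mathbf x$ and $\mathbf y$ together have more than $3\alpha n$ bad letters.
\end{claim}

\begin{proof}
Suppose first that $\mathbf x$ has more than $\alpha n$ bad letters. Choose $v$ and the positions of the bad letters, and then choose the letters from right to left. When $x_i$ is chosen, $\xi_i$ is known. This gives at most $|E|(2b)^nq^{(1-\alpha)n}$ words.

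Otherwise $\mathbf x$ has at most $\alpha n$ bad letters and $\mathbf y$ has more than $2\alpha n$. By the same argument, the number of possibilities for $\mathbf y$ is at most
\[
\sum_{m\le n+2R}(2b)^mq^{m-2\alpha n}\le C(2b)^nq^{(1-2\alpha)n}.
\]
Once $u$ and $\mathbf y$ are chosen, we know $\xi_0=u\eta_0$. Choose the positions of the bad letters of $\mathbf x$, and then choose its letters from left to right. When $x_i$ is chosen, $\xi_{i-1}$ is known. So there are at most $(2b)^nq^{\alpha n}$ possibilities for $\mathbf x$. Multiplying the two bounds proves the claim.
\end{proof}

For the other bypassed words we read $\mathbf x$ and $\mathbf y$ together. For $z\notin E$ let
\[
B'_z=B_z\cup\{s\in S: zo\in U_s\},\qquad\text{so that }|B'_z|\le2b.
\]
We build a path from $(0,0)$ to $(n,m)$. Reading a letter of $\mathbf x$ increases the first coordinate by one, and reading a letter of $\mathbf y$ increases the second. At $(i,j)\ne(n,m)$, with $z=z_{i,j}$, we use the first of the following rules that applies.
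\begin{enumerate}
\item If $i=n$, read $y_{j+1}$.
\item If $i\in\{0,n-1\}$ or $x_{i+1}$ is bad, read $x_{i+1}$.
\item If $j<m$ and $y_{j+1}$ is bad, read $y_{j+1}$.
\item If $x_{i+1}\in B'_z$, read $x_{i+1}$.
\item If $y_{j+1}\in B'_z$, read $y_{j+1}$.
\item Otherwise read both $x_{i+1}$ and $y_{j+1}$.
\end{enumerate}
Moves made by rules (1)--(3) are \emph{free}, those made by (4) and (5) are \emph{forced}, and those made by (6) are \emph{diagonal}.

Suppose that rules (1)--(3) do not apply. Then $0<i<n-1$, so $z\notin E$, and $x_{i+1}$ is good. If $j=m$, then $zo=\xi_i\in U_{x_{i+1}}$ by \eqref{eq:offset}, and rule (4) applies. So rules (5) and (6) are reached only when $j<m$ and both next letters are good. In that case \eqref{eq:offset} gives $\xi_i\in U_{x_{i+1}}\cap zU_{y_{j+1}}$. By (S2), it follows that
\[
x_{i+1}=y_{j+1}\qquad\text{at every diagonal move.}
\]
Moreover, the offsets before and after a diagonal move both lie outside $E$.

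There are five kinds of moves: free or forced in $\mathbf x$, free or forced in $\mathbf y$, and diagonal. The \emph{pattern} of $\mathbf x$ is the sequence of the kinds of its moves. It has length at most $2n+2R$, so there are at most $C\,25^n$ patterns.

\begin{claim}\label{claim:few}
There are at most $C(100b^2q^{1-\alpha})^n$ bypassed words with at most $3\alpha n$ bad letters in $\mathbf x$ and $\mathbf y$ together and at most $(1-4\alpha)n$ diagonal moves.
\end{claim}

\begin{proof}
Choose $u$ and the pattern. Then choose the letters in the order in which they are read, and stop when all of $\mathbf x$ has been read. At each stage the current offset is determined by the earlier choices. Hence a forced move has at most $2b$ possible outcomes. A free or diagonal move has at most $q$ outcomes, and at most $3\alpha n+2$ free moves occur before we stop. The total is at most
\[
C\,25^n(2b)^{2n+2R}\,q^{3\alpha n+2+(1-4\alpha)n}.\qedhere
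\]
\end{proof}

\begin{claim}\label{claim:many}
There are at most $C(50\sqrt b\,q^{8\alpha+1/2})^n$ bypassed words with more than $(1-4\alpha)n$ diagonal moves.
\end{claim}

\begin{proof}
Define a matrix $\Lambda$ indexed by $G\times G$ by
\[
\Lambda(z,z')=\#\{s\in S:szs^{-1}=z'\}\quad\text{if }z,z'\notin E,
\]
and $\Lambda(z,z')=0$ otherwise. Write $\Lambda=\Lambda_1+\Lambda_2$, where $\Lambda_1$ counts the letters $s$ with $z'\in V_s$ and $\Lambda_2$ counts the others. All row and column sums of these matrices are at most $q$. By (S3), the column sums of $\Lambda_1$ and the row sums of $\Lambda_2$ are at most $b$. The Schur test now bounds the operator norm on $\ell^2(G)$:
\[
\|\Lambda\|\le\|\Lambda_1\|+\|\Lambda_2\|\le2\sqrt{bq}.
\]

Choose $u$, $v$, the pattern, and the letters read at the non-diagonal moves. There are at most $n+m-2(1-4\alpha)n\le8\alpha n+2R$ such moves, so the number of choices is at most $C\,25^nq^{8\alpha n}$. Each non-diagonal move now changes the offset by a known permutation of $G$, of the form $z\mapsto x^{-1}z$ or $z\mapsto zy$. A diagonal move with letter $s$ changes it from $z\notin E$ to $s^{-1}zs\notin E$.

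Since $S$ is symmetric, the number of ways to fill in the diagonal letters is at most the $(u,v)$ entry of a product of permutation matrices and at most $n$ copies of $\Lambda$. This entry is at most $(2\sqrt{bq})^n$.
\end{proof}

Every bypassed word is counted in one of the three claims. Since $1-\alpha=8\alpha+1/2=17/18$, the lemma follows.
\end{proof}

\section{Bounds on the distance to geodesics and the CLT}\label{sec:proof}

We first show that a Schottky structure gives the CLT when $|S|$ is large compared with $b$. We then construct such structures for random enlargements, with a constant $b$ that does not depend on $k$.

\begin{thm}\label{thm:criterion}
Let $G$ be an infinite group. Suppose that $(G,S)$ has a Schottky structure with constant $b$, and that $|S|\ge(200b^2)^{36}$. Then properties \textup{(1)--(3)} of Theorem \ref{thm:main} hold for every measure balanced on $S$.
\end{thm}

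\begin{proof}
By Proposition \ref{prop:MS} it is enough to prove \eqref{eq:track}. Let $q=|S|$. By Lemma \ref{lem:count}, a given block of $j\ge2$ consecutive increments forms a bypassed word with probability at most
\[
C\big(100b^2q^{17/18}q^{-35/36}\big)^j=C\big(100b^2q^{-1/36}\big)^j\le C\,2^{-j}.
\]

Let $t\ge0$ be an integer, and suppose that $d_S(Z_m,\gamma)>R+t$ for some geodesic $\gamma$ from $\id$ to $Z_n$. Call $i\in\{0,\dots,n\}$ a \emph{contact time} if $Z_iE$ meets $\gamma$. Then $0$ and $n$ are contact times, and no $i$ with $|i-m|\le t$ is one. Let $i_0<m<i_1$ be the contact times closest to $m$. We have $j\coloneqq i_1-i_0\ge2t+2$.

Pick $u,v\in E$ such that $Z_{i_0}u$ and $Z_{i_1}v$ lie on $\gamma$. Let $\mathbf y$ be the word read along $\gamma$ from the first of these points to the second, going backwards if necessary. As $\gamma$ is a geodesic, $\mathbf y$ has length at most $j+2R$. There is no contact time strictly between $i_0$ and $i_1$, so the offsets in Definition \ref{def:bypassed} lie outside $E$. Hence $(X_{i_0+1},\dots,X_{i_1})$ is bypassed.

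For each $j$ there are at most $j$ possible values of $i_0$. The probability that such a geodesic exists is therefore at most $\sum_{j\ge2t+2}Cj2^{-j}\le C'2^{-t}$. This gives \eqref{eq:track} after enlarging the constant.
\end{proof}

\subsection{The case of linear groups}
We use the notation of Subsection \ref{sub:coupling}. We work over an algebraically closed field, so that every projective transformation has a fixed point.

\begin{lem}\label{lem:generic}
Let $\rho\colon G\to\PGL_d(\K)$ be strongly irreducible and proximal, let $\LL$ be an algebraic closure of $\K$, and fix $k\ge d$. With probability tending to $1$ as $N\to\infty$, the set $D$ has $2k$ elements and there are subsets $U_s\subset\Proj(\LL^d)$, $s\in D$, with the following properties.
\begin{enumerate}
\item[(i)] Every proper projective subspace meets fewer than $d$ of the sets $U_s$.
\item[(ii)] For every $\xi\in\Proj(\LL^d)$, fewer than $d$ elements $s\in D$ satisfy $\rho(s)\xi\notin U_s$.
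\item[(iii)] If $x_1,y_1,\dots,x_{d^2},y_{d^2}$ are distinct elements of $D$, then no $T\in\PGL_d(\LL)$ satisfies $U_{x_j}\cap TU_{y_j}\neq\emptyset$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
In Step 1 we find the limits of the matrices $\rho(g_i)$. In Step 2 we check that these limits are in general position, and in Step 3 we define the sets $U_s$.

\subsection*{Step 1}
For $i\in I$, let the vector $v_i\in\K^d$ represent $\mathsf v(\omega^i)$, and let the linear form $f_i$ represent $\mathsf f(\check\omega^{-i})$. The $v_i$ are independent, and so are the $f_i$. Write $v_i\otimes f_i$ for the matrix of $w\mapsto f_i(w)v_i$. We claim that
\begin{equation}\label{eq:limit}
\rho(g_i)\longrightarrow[v_i\otimes f_i]\quad\text{in probability in }\Proj(\mathrm M_d(\K)).
\end{equation}
Let $\omega^{(N)}$ consist of the $N$ letters of $g_i$ followed by new independent letters. By Theorem \ref{thm:furstenberg}(1), the distance from $\rho(g_i)$ to the set of rank one matrices with image $\mathsf v(\omega^{(N)})$ tends to zero in probability. By Lemma \ref{lem:coupling} we may replace $\mathsf v(\omega^{(N)})$ by $\mathsf v(\omega^i)$. Reading the letters backwards and using Theorem \ref{thm:furstenberg}(2), we get the same conclusion for the set of rank one matrices with kernel $\ker f_i$. These two compact sets meet only in $[v_i\otimes f_i]$, which proves \eqref{eq:limit}.

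\subsection*{Step 2}
The laws of $\mathsf v$ and $\mathsf f$ do not charge proper subspaces. So, almost surely, any $d$ of the $v_i$ are linearly independent, and any $d$ of the $f_i$ are linearly independent.

Next, fix distinct indices $i_1,i_1',\dots,i_{d^2},i'_{d^2}\in I$. We claim that almost surely the linear system
\begin{equation}\label{eq:system}
(Tv_{i'_j})\wedge v_{i_j}=0,\qquad 1\le j\le d^2,
\end{equation}
has only the solution $T=0$ in $\mathrm M_d(\K)$. Impose the conditions one at a time, and condition on the vectors that occur in the first $j-1$ of them. If these conditions have a solution $T\ne0$, fix one. Then almost surely $Tv_{i'_j}\ne0$, and, since $d\ge2$, almost surely $v_{i_j}$ is not proportional to $Tv_{i'_j}$. Thus each condition lowers the dimension of the solution space until it reaches zero. As the initial dimension is $d^2$, the claim follows.

\subsection*{Step 3}
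Extend the absolute value of $\K$ to $\LL$, and give $\LL^d$ the maximum norm. The properties of the $v_i$ found in Step 2 express the non-vanishing of finitely many determinants. Hence there is a random $\varepsilon>0$, not depending on $N$, such that they remain true over $\LL$ when each $v_i$ is replaced by any $w\in\LL^d$ with $\|w-v_i\|<\varepsilon$.

The limits in \eqref{eq:limit} are distinct, so the $g_i$ are distinct with probability tending to $1$. On this event put
\[
U_{g_i}=\{[w]:w\in\LL^d,\ \|w-v_i\|<\varepsilon\}.
\]
Properties (i) and (iii) hold by the choice of $\varepsilon$.

Any $d$ of the forms $f_i$ are the rows of an invertible matrix. So there is a random $c>0$, not depending on $N$, such that each $w\in\LL^d$ of norm one satisfies $|f_i(w)|<c$ for fewer than $d$ indices $i$. By \eqref{eq:limit}, with probability tending to $1$ each $\rho(g_i)$ is represented by a matrix $T_i$ whose entries differ from those of $v_i\otimes f_i$ by less than $c\varepsilon/d$. If $\|w\|=1$ and $|f_i(w)|\ge c$, then
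\[
\big\|f_i(w)^{-1}T_iw-v_i\big\|<\varepsilon,
\]
so $\rho(g_i)[w]\in U_{g_i}$. This proves (ii).
\end{proof}

\begin{prop}\label{prop:linear}
Let $G$ and $S_0$ be as in Theorem \ref{thm:main}. There is $b$ such that for every large $k$, with probability tending to $1$ as $N\to\infty$, we have $|S_{k,N}|\ge2k$ and $(G,S_{k,N})$ has a Schottky structure with constant $b$. For this structure, \textup{(S2)} holds for all $z\in G$.
\end{prop}

\begin{proof}
Take $\rho_1,\dots,\rho_a$ from Corollary \ref{cor:reps}. Let $E=\bigcap_t\ker\rho_t$ and $b=|S_0|+2\sum_td_t^2$. Suppose that the conclusion of Lemma \ref{lem:generic} holds for each $\rho_t$, with sets $U_s^t\subset\Proj(\LL_t^{d_t})$. Let $G$ act on $M=\Proj(\LL_1^{d_1})$ through $\rho_1$. For $s\in D$ define
\[
U_s=U^1_s,\qquad V_s=\{z\in G:\text{ for some $t$, $\rho_t(z)$ is non-trivial and fixes a point of }U_s^t\}.
\]
For the other letters put $U_s=V_s=\emptyset$.

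Condition (S1) follows from (i) and (ii), because a point is a proper projective subspace.

For (S2), let $z\in G$. Consider the pairs $(x,y)$ of distinct letters with $U_x\cap zU_y\neq\emptyset$, and take a maximal family of such pairs in which no letter occurs twice. By (iii) the family has fewer than $d_1^2$ members. By maximality, we may take for $B_z$ the set of letters that occur in it.

For (S3), note that the fixed points of a non-trivial element of $\PGL_{d_t}(\LL_t)$ form a non-empty union of at most $d_t$ proper projective subspaces. By (i), each $z$ lies in at most $\sum_td_t^2$ of the sets $V_s$. If $z\notin E$, choose $t$ with $\rho_t(z)$ non-trivial, and a fixed point $\xi$ of $\rho_t(z)$. Then $\rho_t(szs^{-1})$ is non-trivial and fixes $\rho_t(s)\xi$. By (ii), $szs^{-1}\in V_s$ for all but at most $|S_0|+d_t$ letters $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
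The constant $b$ of Proposition \ref{prop:linear} does not depend on $k$. Take any large $k$ with $2k\ge(200b^2)^{36}$ and apply Theorem \ref{thm:criterion}.
\end{proof}

\subsection{The case of wreath products}

\begin{proof}[Proof of Theorem \ref{thm:more}(a)]
Let $S_A$ be the generating set of $A$, and let $S_H=S_{k,N}$. Suppose that $(H,S_H)$ has the structure $(E,M,U_s,V_s)$ of Proposition \ref{prop:linear}, with constant $b$. We will build a Schottky structure with constant $3b+|S_A|$ on $(A\wr H,S_A\cup S_H)$. The result then follows from Theorem \ref{thm:criterion}.

Keep $E\subset H$, the set $M$ and the sets $U_s$, and let $A\wr H$ act on $M$ through $H$. Assign empty sets to the letters outside $S_H$. Then (S1) holds. Condition (S2) holds because it holds for all elements of $H$.

Fix $o\in M$. For $s\in S_H$, let $V'_s$ consist of the pairs $(f,h)$ such that either $h\in V_s$, or $f$ is non-trivial and $xo\in U_s$ for at least half of the points $x\in\supp f$. By (S1) and averaging over $\supp f$, a given $f$ satisfies the second condition for at most $2b$ letters. So each element lies in at most $3b$ of the sets $V'_s$.

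Now let $z=(f,h)\notin E$. If $h\notin E$, then $szs^{-1}\in V'_s$ for all but at most $b$ letters of $S_H$. Otherwise $f$ is non-trivial. Averaging again, there are at most $2b$ letters $s\in S_H$ such that $sxo\notin U_s$ for more than half of the points $x\in\supp f$. Since $\supp(s.f)=s\cdot\supp f$, all other letters of $S_H$ satisfy $szs^{-1}\in V'_s$. This proves (S3).
\end{proof}

\subsection{The case of products of hyperbolic spaces}

The verification of (S1) below is standard; compare \cite[Lemma 4.1]{AGGHLU}.

\begin{proof}[Proof of Theorem \ref{thm:more}(b)]
Let $Y_1,\dots,Y_a$ be the spaces, with base points $o_t$. We write $|g|_t$ for the distance from $o_t$ to $go_t$, and $(\cdot\,|\,\cdot)$ for the Gromov product at the base point. Choose $\delta\ge0$ such that $(p|p'')\ge\min\{(p|p'),(p'|p'')\}-\delta$ in every factor. The definition of the Gromov product gives
\begin{equation}\label{eq:gromov}
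(gp\,|\,go_t)+(p\,|\,g^{-1}o_t)=|g|_t\qquad(g\in G,\ p\in Y_t).
\end{equation}

By \cite[Theorem 1.1]{MT}, the sequence $\omega_1\cdots\omega_no_t$ converges almost surely to a point of $\partial Y_t$, and the law of this point has no atoms. By Lemma \ref{lem:coupling}, $g_io_t$ converges in probability to the boundary point associated with $\omega^i$. These $2k$ boundary points are almost surely distinct. Hence $|g_i|_t\to\infty$ in probability, while
\[
r\coloneqq2\delta+\max_t\max_{i\ne j}\,(g_io_t\,|\,g_jo_t)
\]
is tight. So, with probability tending to $1$, we have $|g_i|_t>2r$ for all $i$ and $t$. We work on this event, on which $|D|=2k$.

For $s\in D$ let $U^t_s=\{p\in Y_t:(p\,|\,so_t)>r\}$. For fixed $t$ these sets are disjoint, and $so_t\in U_s^t$. By \eqref{eq:gromov},
\begin{equation}\label{eq:pingpong}
s\,(Y_t\setminus U^t_{s^{-1}})\subset U_s^t.
\end{equation}
For each $w\in Y_t$, at most one of the sets $U^t_s$ contains a point $p$ with $(p|w)>r$. Indeed, two such sets $U_s^t$ and $U^t_{s'}$ would give $(so_t|s'o_t)>r-2\delta$.

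Let $E=\{z:|z|_t\le2r\text{ for all }t\}$, which is finite by properness. Put $M=\prod_tY_t$ and, for $s\in D$,
\[
U_s=\prod_tU^t_s,\qquad V_s=\{z\in G:zo_t\in U^t_s\text{ for some }t\}.
\]
The other letters get empty sets. We check Definition \ref{def:structure} with $b=|S_0|+a+2$. Condition (S1) follows from disjointness and \eqref{eq:pingpong}, and the first half of (S3) follows from disjointness.

Let $z\notin E$ and choose $t$ with $|z|_t>2r$. If $p\in U^t_y$ and $zp\in U^t_x$, then \eqref{eq:gromov} gives $(zp|zo_t)>r$ or $(p|z^{-1}o_t)>r$. The first is possible for at most one $x$, and the second for at most one $y$. So there is a set $B_z$ of at most two letters such that $U^t_x\cap zU^t_y=\emptyset$ for all $x,y\in D\setminus B_z$, including $x=y$. This proves (S2).

Finally, let $s\in D$ with $s^{-1}\notin B_z$. Taking $x=y=s^{-1}$ shows that $zs^{-1}o_t\notin U^t_{s^{-1}}$. By \eqref{eq:pingpong}, $szs^{-1}o_t\in U^t_s$. This proves (S3), and Theorem \ref{thm:criterion} applies as soon as $2k\ge(200b^2)^{36}$.
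\end{proof}

\section{A linear group without the CLT}\label{sec:counter}

Let $G$ be the group of Theorem \ref{thm:counter}, and let $\pi\colon F_2\to\Z^2$ be the abelianization. The group $G$ is generated by $F_2$ and the lamp at the origin, and it is non-amenable. It embeds in $(\Z/2\Z\wr\Z^2)\times F_2$. Both factors embed in $\mathrm{GL}_2(\mathbb F_2(x,y))$, so $G$ is linear.

The projection of the walk to $\Z^2$ is recurrent, so the lamps do not contribute to the drift. However, the walk lights many lamps during loops in $F_2$, and a geodesic has to make a separate detour for each of them.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $\overline Z_n$ and $\overline S$ be the images of $Z_n$ and $S$ in $F_2$. Put $P_n=\pi(\overline Z_n)$ and
\[
\Delta_n=|Z_n|_S-|\overline Z_n|_{\overline S}\ge0.
\]
We measure distances in $F_2$ in its standard Cayley tree unless stated otherwise, and we use the $\ell^1$ norm on $\Z^2$. Then $\pi$ is $1$-Lipschitz. Choose an integer $r\ge1$ such that, for every $(f,h)\in S\cup\supp\mu$, the element $h$ has length at most $r$ and $\supp f$ lies in the ball of radius $r$ about the origin. Let $J_n$ be the segment of the tree from $\id$ to $\overline Z_n$. Any sequence from $\id$ to $\overline Z_n$ with steps of length at most $r$ passes within distance $r$ of every vertex of $J_n$.

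In Step 1 we bound the cost of a detour from below. In Step 2 we identify the drift. In Steps 3 and 4 we show that many detours are needed.

\subsection*{Step 1}
We claim that there is $r_1$ with the following property. A path from $\id$ to $\overline Z_n$ in the Cayley graph of $(F_2,\overline S)$, of length $|\overline Z_n|_{\overline S}+\Delta$, has at most $2\Delta$ vertices at distance more than $r_1$ from $J_n$.

Consider a maximal run of $j$ consecutive vertices at distance more than $r$ from $J_n$. The run and its two neighbors on the path lie in one component of the complement of $J_n$. So the two neighbors have the same nearest point on $J_n$, and they are at distance at most $2r$ from each other. Their $\overline S$-distance is then at most a constant $c_1$, and the path can be shortened by at least $j-c_1$. Put $r_1=(2c_1+1)r$. If the run reaches distance more than $r_1$ from $J_n$, then $j\ge2c_1$, and we save at least $j/2$. The total saving over all such runs is at most $\Delta$, which proves the claim.

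\subsection*{Step 2}
Lift an $\overline S$-geodesic from $\id$ to $\overline Z_n$ to a word in $S$, with product $g$. Then $Z_ng^{-1}=(f,\id)$ for some $f$. By Step 1 with $\Delta=0$, the support of $f$ lies in the $(r_1+2r)$-neighborhood of $\mathcal R_n=\{P_0,\dots,P_n\}$. This neighborhood is connected, contains the origin, and has at most $C|\mathcal R_n|$ points. The depth-first traversal of a spanning tree of it spells a word that is trivial in $F_2$. Inserting lamp switches in this word shows that $|(f,\id)|_S\le C|\mathcal R_n|$. Hence $\Delta_n\le C|\mathcal R_n|$.

The walk $(P_n)$ is recurrent, so $\E|\mathcal R_n|=o(n)$. Thus $\ell$ is also the drift of $|\overline Z_n|_{\overline S}$. By the CLT for hyperbolic groups \cite{BQhyp}, the sequence $(|\overline Z_n|_{\overline S}-\ell n)/\sqrt n$ is tight. It is therefore enough to find $c>0$ such that
\begin{equation}\label{eq:goal}
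\Prob\big(\Delta_n\ge cn/(\log n)^2\big)\ge c\qquad\text{for all large }n.
\end{equation}

\subsection*{Step 3}
Put $r_2=r_1+2r$. The walk $(P_n)$ is symmetric and irreducible on $\Z^2$, and has bounded steps. So, for a fixed $p\in\Z^2$ of sufficiently large norm,
\begin{equation}\label{eq:avoid}
a_n\coloneqq\Prob\big(\|P_i-p\|>r_2\text{ for all }i\le n\big)\asymp\frac1{\log n}.
\end{equation}
This is classical; see \cite[Chapters 4 and 6]{LL}. The upper bound already holds for the probability of avoiding one point. The lower bound follows by stopping the potential kernel, which grows logarithmically, when $P_i-p$ leaves the annulus with radii $r_2$ and $\|p\|+r(n+1)$.

Choose a word $(w_1,\dots,w_L)$ in $\supp\mu$ whose product is $(\delta_p,\id)$, the lamp at $p$. Call a time $t\in[n/3,2n/3]$ \emph{exposed} if $(X_{t+1},\dots,X_{t+L})=(w_1,\dots,w_L)$ and
\[
\|P_i-(P_t+p)\|>r_2\qquad\text{for all }i\in[0,t]\cup[t+L,n].
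\]
Let $W$ be the number of exposed times. Note that $\overline Z_{t+L}=\overline Z_t$ when $t$ is exposed. By independence and symmetry, $t$ is exposed with probability $\mu(w_1)\cdots\mu(w_L)\,a_t\,a_{n-t-L}$. So \eqref{eq:avoid} gives $\E W\ge cn/(\log n)^2$.

Suppose that $t$ and $t'\ge t+\sqrt n$ are both exposed, and let $j=\lfloor\sqrt n/3\rfloor$. For large $n$ this requires four independent avoidance events, on the time intervals
\[
[t-j,t],\qquad[t+L,t+L+j],\qquad[t'-j,t'],\qquad[t'+L,t'+L+j].
\]
Each has probability $a_j$. The pairs with $|t-t'|<\sqrt n$ contribute $O(n^{3/2})$ to $\E W^2$. Hence $\E W^2\le Cn^2/(\log n)^4$. By the Paley--Zygmund inequality, there is $c>0$ such that $W\ge cn/(\log n)^2$ with probability at least $c$.

\subsection*{Step 4}
Let $t$ be exposed. The lamp at $P_t+p$ is lit in $Z_n$, because the increments outside the block $(X_{t+1},\dots,X_{t+L})$ do not affect it. The points $\overline Z_i$ with $i\in[0,t]\cup[t+L,n]$ form a sequence from $\id$ to $\overline Z_n$ with steps of length at most $r$. It follows that this lamp is at distance more than $r_2-r=r_1+r$ from $\pi(J_n)$.

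If $t'\ge t+L$ is also exposed, then the walk comes within distance $r$ of $P_{t'}+p$ during $[t',t'+L]$, so $P_{t'}+p\ne P_t+p$. The exposed times therefore give at least $W/L$ distinct lamps.

For each of these lamps, an $S$-geodesic from $\id$ to $Z_n$ contains a vertex $(f,h)$ with $\pi(h)$ within distance $r$ of the lamp. Such an $h$ is at distance more than $r_1$ from $J_n$, and one vertex serves at most $(2r+1)^2$ lamps. Applying Step 1 to the projection of the geodesic, we obtain
\[
W\le2L(2r+1)^2\,\Delta_n.
\]
Together with Step 3, this proves \eqref{eq:goal}.
\end{proof}

\end{document}
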